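# Binomial tails are extremal: the exact form of Hoeffding's inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a sum of $n$ independent $[0,1]$-valued random variables, not necessarily identically distributed, with $\mathbb ES=np$. We prove that
$$\mathbb P(S\ge k)\le \mathbb P(\mathrm{Bi}(n,p)\ge k)\qquad\text{for every integer }k\ge np+1 .$$
This removes the factor $e$ from Bentkus's inequality and solves the extremal problem behind Hoeffding's inequality at these thresholds. At real thresholds the bound is the incomplete beta function. We also prove the sharp inequality $\mathbb P(S\ge \mathbb ES+\delta)<\max(e^{-\delta},1/2)$ for all $\delta>0$, so every median of $S$ is within $\log 2$ of its mean. As consequences, the Chvátal–Janson theorem and the Clopper–Pearson confidence bounds extend from coin tossing to arbitrary independent bounded variables.

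## 1. Introduction

Janson [J] studied the probability
$$q_m=\mathbb P(\mathrm{Bi}(n,m/n)\le m)$$
that a binomial variable is at most its expectation. For large $n$ he proved Chvátal's conjecture that $q_m$ is smallest when $m$ is the integer closest to $2n/3$. Barabesi, Pratelli and Rigo [BPR] and Sun [S] then proved it for all $n\ge2$.

Binomial probabilities are the standard benchmark for sums of bounded variables. This paper is about whether they are actually the worst case.

> Let $X_1,\dots,X_n$ be independent with values in $[0,1]$, and let $S=\sum X_i$ have mean $\mu=np$. How large can $\mathbb P(S\ge t)$ be?

### Previous results

**General bounds.** Hoeffding [H3] showed that the Chernoff bound for $\mathrm{Bi}(n,p)$ holds for $S$. Talagrand [T] inserted a missing factor, with an unspecified constant. Bentkus [B] proved that, for integers $k$,
$$\mathbb P(S\ge k)\le e\,\mathbb P(\mathrm{Bi}(n,p)\ge k), \tag{1}$$
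with log-linear interpolation between integers. His argument compares expectations of convex functions and also applies to martingales. He wrote that finding the precise constants in the independent and i.i.d. cases "is considered a very difficult mathematical problem".

**Exact results.** To our knowledge, exact answers were known only in special cases.

- Hoeffding [H2] solved the problem for $\{0,1\}$-valued variables. There the binomial law is extremal for integers $k\ge np+1$.
- Dance [D] solved it for arbitrary $[0,1]$-valued variables at the single threshold $t=n-1$, in the equivalent form of a bound on $\mathbb P(S\le1)$.
- Dzindzalieta, Juškevičius and Šileikis [DJS] solved the analogous problem for symmetric variables.
- The i.i.d. version was posed as Problem 86-6 in *SIAM Review* and Problem 294 in *Statistica Neerlandica*. Meester [M] solved it for $n=2$ and showed that Bernoulli variables are not extremal there at non-integer thresholds.

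**One-sided bounds on the summands.** For variables that are only assumed nonnegative, the corresponding problems were settled in 2026. These are the conjectures of Gaffke [VT], Feige [F+, NW], Samuels [L], and Łuczak, Mieczkowska and Šileikis [CSW]. They concern a different class of variables, and we do not use them.

### New results

For $0<p<1$ and $0<t<n+1$ put
$$T_{n,p}(t)=\frac{\int_0^p x^{t-1}(1-x)^{n-t}\,dx}{\int_0^1 x^{t-1}(1-x)^{n-t}\,dx}.$$
This is strictly decreasing in $t$. For integers $1\le k\le n$ it satisfies $T_{n,p}(k)=\mathbb P(\mathrm{Bi}(n,p)\ge k)$.

**Theorem 1.** *Let $X_1,\dots,X_n$ be independent with values in $[0,1]$, and let $S=\sum X_i$ have mean $np$, where $0<p<1$. For every real $t$ with $np+1\le t\le n$,*
$$\mathbb P(S\ge t)\le T_{n,p}(t). \tag{2}$$
*Equality holds if and only if $t$ is an integer and every $X_i$ is Bernoulli$(p)$.*

*The same holds for any finite number of independent variables $X_i\in[0,r_i]$ with $0<r_i\le1$, where now $n=\sum r_i$ need not be an integer.*

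Applying the theorem also to the variables $1-X_i$, we get, for integers $k$,
$$\begin{aligned}\mathbb P(S\ge k)&\le \mathbb P(\mathrm{Bi}(n,p)\ge k) &&(k\ge np+1),\\ \mathbb P(S\le k)&\le \mathbb P(\mathrm{Bi}(n,p)\le k) &&(k\le np-1).\end{aligned}$$
Appending zero summands and letting their number tend to infinity gives the same two inequalities with the Poisson law of mean $\mathbb ES$.

The $1$ in the condition $t\ge np+1$ cannot be replaced by a smaller constant. If $k=1$, $0<\mu<1$ and $n\ge 2$, a single Bernoulli$(\mu)$ variable gives $\mathbb P(S\ge1)=\mu>1-(1-\mu/n)^n$. Our second theorem covers these smaller deviations.

**Theorem 2.** *Let $S$ be a finite sum of independent random variables, each taking values in an interval of length $1$. For every $\delta>0$,*
$$\mathbb P(S\ge \mathbb ES+\delta)<\max\{e^{-\delta},\tfrac12\}.$$
*The right side is best possible for every $\delta$. In particular, every median $M$ of $S$ satisfies $|M-\mathbb ES|<\log 2$, and $\log 2$ is best possible.*

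For binomial and Poisson variables the median bound is due to Hamza [Ha]. For the sums in Theorem 2, the sharp form of Feige's inequality [L] gives the larger bound $\max\{1/(1+\delta),\,1-1/e\}$.

In the following corollaries, $S$ is a sum of $n$ independent $[0,1]$-valued variables with mean $np$.

**Corollary 3 (Chvátal's theorem for bounded variables).** *For each $m\in\{0,\dots,n\}$, the minimum of $\mathbb P(S<m+1)$ over all $S$ with mean $m$ is $q_m$. Hence, for $n\ge2$, the minimum of $\mathbb P(S<\mathbb ES+1)$ over all $S$ with integer mean is attained by $\mathrm{Bi}(n,m/n)$ with $m$ the integer closest to $2n/3$.*

**Corollary 4 (the constant in Bentkus's inequality).** *The best constant in (1) is $1$ for integers $k\ge np+1$. If all integers $k$ are allowed, the best constant is $2$.*

**Corollary 5 (Clopper–Pearson bounds for bounded variables).** *Let $0<\alpha\le1/4$. For $2\le s\le n$ let $\ell(s)$ be the $\alpha$-quantile of the $\mathrm{Beta}(s,n+1-s)$ law, and for $0\le s<2$ let $\ell(s)=\alpha s/n$. Then*
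$$\mathbb P\bigl(p\ge \ell(S)\bigr)\ge1-\alpha .$$
*No nondecreasing function with this property exceeds $\ell$ at any integer in $\{1,\dots,n\}$.*

At integers $s\ge2$, $\ell(s)$ is exactly the Clopper–Pearson lower bound. For $\{0,1\}$-valued variables, Corollary 5 is known; see [MT].

We do not determine the exact maximum, for given $n$ and $\mu$, at non-integer $t$ or at an integer lying strictly between $\mu$ and $\mu+1$.

### Method

At an extremal sum, the probability that a summand is pivotal is proportional to its size. We tilt such a sum exponentially, so that the tail probability moves from $0$ to $1$. We bound its derivative from above for negative tilts and from below for positive tilts. The unknown proportionality constant then cancels. What remains is a bound on the *odds* of the tail event in terms of the cumulant generating function alone, and this bound is an equality for the binomial law.

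Several ingredients are classical: the reduction to two-point laws [H1], Lagrange conditions for this problem [H2, M], exponential tilting, and the Margulis–Russo formula. The level-set substitution in Section 3 is the one traditionally used for Ramanujan's problem on the Poisson median.

## 2. Extremal sums

Fix $r_1,\dots,r_N\in(0,1]$ and put $n=\sum r_i$. Fix $\mu$ and $t$ with
$$0<\mu<t\le n,\qquad \delta:=t-\mu .$$
Call $S=\sum X_i$ *admissible* if the $X_i\in[0,r_i]$ are independent and $\mathbb ES=\mu$. Let $F$ be the supremum of $\mathbb P(S\ge t)$ over admissible sums, and call $S$ *extremal* if it attains $F$. Call $S$ *two-point* if each $X_i$ takes at most two values.

**Lemma 6.** *We have $0<F<1$, and a two-point extremal sum exists. The joint law of the summands of any extremal sum is a mixture of the joint laws of two-point extremal sums.*

*Proof.* The admissible tuples of laws form a weakly compact set. Since $\{\sum x_i\ge t\}$ is closed, its probability is upper semicontinuous on this set. So an extremal sum exists. Markov's inequality gives $F\le\mu/t<1$. Taking $X_i=r_i\cdot\mathrm{Bernoulli}(\mu/n)$ shows that $F>0$.

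A nondegenerate law $\nu$ with mean $m$ can be written as
$$\nu=\nu(\{m\})\,\epsilon_m+\frac1{\int (y-m)_+\,d\nu(y)}\iint_{x<m<y}\bigl[(y-m)\epsilon_x+(m-x)\epsilon_y\bigr]\,d\nu(x)\,d\nu(y),$$
where $\epsilon_x$ is the point mass at $x$. Thus $\nu$ is a mixture of laws with mean $m$ on at most two points.

Apply this independently to the summands of an extremal sum. Each resulting two-point sum is admissible, so its tail probability is at most $F$. The average of these probabilities is $F$. Hence almost all of them equal $F$. ∎

From now on, let $S$ be a two-point extremal sum. Collecting constants, write
$$S=b+\sum_{i\in J}a_iB_i .$$
Here $b\ge0$, $0<a_i\le1$, and the $B_i$ are independent Bernoulli$(p_i)$ variables with $0<p_i<1$. Since $0<F<1$,
$$b<t\le b+\sum_{i\in J}a_i . \tag{3}$$
Put
$$\sigma_i^2=a_i^2p_i(1-p_i),\qquad v=\operatorname{Var}S=\sum_{i\in J}\sigma_i^2>0 .$$
Let
$$\Pi_i=\{t-a_i\le S-a_iB_i<t\}$$
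be the event that $i$ is pivotal. It does not depend on $B_i$.

**Lemma 7.** *There is $\theta>0$ such that $\mathbb P(\Pi_i)=\theta a_i$ for all $i\in J$.*

*Proof.* With $b$ and the $a_i$ fixed, $\mathbb P(S\ge t)$ is a multi-affine polynomial in $(p_i)$. Conditioning on $B_i$ gives
$$\frac{\partial}{\partial p_i}\mathbb P(S\ge t)=\mathbb P(\Pi_i). \tag{4}$$
Small changes of $(p_i)$ that preserve $\sum a_ip_i$ keep $S$ admissible. By extremality, the gradient is therefore a multiple $\theta\,(a_i)_{i\in J}$. By (3), some index is pivotal with positive probability, so $\theta>0$. ∎

## 3. The tilting inequality

Let $\Lambda(\lambda)=\log\mathbb Ee^{\lambda(S-\mu)}$, and let $\mathbb P_\lambda$ have density $e^{\lambda(S-\mu)-\Lambda(\lambda)}$ with respect to $\mathbb P$. Under $\mathbb P_\lambda$ the $B_i$ are independent, with success probabilities
$$p_i(\lambda)=\frac{p_ie^{\lambda a_i}}{Z_i},\qquad Z_i=1-p_i+p_ie^{\lambda a_i}.$$
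Consequently
$$\Lambda'(\lambda)=\sum_i a_i\bigl(p_i(\lambda)-p_i\bigr)=\sum_i\frac{\sigma_i^2}{Z_i}\cdot\frac{e^{\lambda a_i}-1}{a_i}. \tag{5}$$
We shall twice use the convexity inequality
$$e^{ax}-1\le a(e^x-1)\qquad(0\le a\le1,\ x\in\mathbb R). \tag{6}$$

**Proposition 8.** *Put*
$$g(\lambda)=e^{\lambda\delta-\Lambda(\lambda)}\,\frac{\Lambda'(\lambda)}{e^\lambda-1}.$$
*Then*
$$F\le\theta\int_{-\infty}^0g(\lambda)\,d\lambda,\qquad 1-F\ge\theta\int_0^\infty g(\lambda)\,d\lambda. \tag{7}$$
*Moreover,*
$$\delta F\le\theta v. \tag{8}$$

*Proof.* Let $f(\lambda)=\mathbb P_\lambda(S\ge t)$. Then $f(0)=F$. By (3), $f(-\infty)=0$ and $f(+\infty)=1$.

We have $p_i'(\lambda)=a_i\,p_i(\lambda)(1-p_i)/Z_i$. By (4) and the independence of $\Pi_i$ and $B_i$,
$$f'(\lambda)=\sum_ip_i'(\lambda)\,\mathbb P_\lambda(\Pi_i)=\sum_i\frac{a_i(1-p_i)}{Z_i}\;\mathbb P_\lambda\bigl(\Pi_i\cap\{B_i=1\}\bigr). \tag{9}$$

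By Lemma 7, the event $\Pi_i\cap\{B_i=1\}$ has $\mathbb P$-probability $\theta a_ip_i$. On this event $S\ge t$. So the density of $\mathbb P_\lambda$ there is at least $e^{\lambda\delta-\Lambda(\lambda)}$ if $\lambda>0$, and at most this quantity if $\lambda<0$. Hence
$$f'(\lambda)\ \ge\ \theta\,e^{\lambda\delta-\Lambda(\lambda)}\sum_i\frac{\sigma_i^2}{Z_i}\qquad(\lambda>0),$$
with the reverse inequality for $\lambda<0$.

By (5) and (6), $\Lambda'(\lambda)\le(e^\lambda-1)\sum_i\sigma_i^2/Z_i$ for every $\lambda$. Dividing by $e^\lambda-1$ gives
$$\sum_i\frac{\sigma_i^2}{Z_i}\ \ge\ \frac{\Lambda'(\lambda)}{e^\lambda-1}\qquad(\lambda>0),$$
again with the reverse inequality for $\lambda<0$.

Thus $f'\ge\theta g$ on $(0,\infty)$ and $f'\le\theta g$ on $(-\infty,0)$. Integrating proves (7).

Finally, by (9),
$$\delta F\le\mathbb E\bigl[(S-\mu)\mathbf 1_{\{S\ge t\}}\bigr]=f'(0)=\theta v .\qquad∎$$

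### A change of variables

Put
$$w=1-e^{-\lambda}\in(-\infty,1),\qquad \psi(w)=\Lambda(\lambda),\qquad K(w)=\frac{(1-w)^{1-\delta}}{|w|}.$$

Call a $C^1$ function $\chi$ on $(-\infty,1)$ a *well* if $\chi(0)=0$, $w\chi'(w)>0$ for $w\ne0$, and $\chi\to\infty$ at both ends of the interval. Since $\Lambda$ is strictly convex with minimum $\Lambda(0)=0$, the function $\psi$ is a well. For a well $\chi$, define
$$L(\chi)=\int_{-\infty}^0K\,|\chi'|\,e^{-\chi}\,dw,\qquad R(\chi)=\int_0^1K\,|\chi'|\,e^{-\chi}\,dw .$$
Since $K(w)=e^{\lambda\delta}/|e^\lambda-1|$, the inequalities (7) read
$$F\le\theta L(\psi),\qquad 1-F\ge\theta R(\psi). \tag{10}$$

For $u>0$, the equation $\chi(w)=u$ has exactly two roots $w_-(u)<0<w_+(u)$. Substituting $u=\chi(w)$ gives
$$L(\chi)=\int_0^\infty K(w_-(u))\,e^{-u}\,du,\qquad R(\chi)=\int_0^\infty K(w_+(u))\,e^{-u}\,du. \tag{11}$$

**Lemma 9.** *We have $0<v/\mu<1$, and for all $w<1$,*
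$$\psi'(w)\ge\frac{vw}{(1-w)\bigl(1-\frac v\mu w\bigr)} .$$

*Proof.* Put $\gamma_i=a_ip_i$ and $\beta_i=a_i(1-p_i)\in(0,1)$. Then
$$b+\sum_i\gamma_i=\mu,\qquad\sum_i\gamma_i\beta_i=v,$$
so $v<\mu$.

Let $w_i=(1-e^{-\lambda a_i})/a_i$. Then $\beta_iw_i<1$, and $w_i\ge w$ by (6). Since $Z_ie^{-\lambda a_i}=1-\beta_iw_i$, formula (5) gives
$$\Lambda'(\lambda)=\sum_i\gamma_i\frac{\beta_iw_i}{1-\beta_iw_i}\ \ge\ \sum_i\gamma_i\,h(\beta_i),\qquad h(\beta):=\frac{\beta w}{1-\beta w}.$$
We have $h(0)=0$, and $h''(\beta)=2w^2/(1-\beta w)^3\ge0$ on $[0,1]$. Apply Jensen's inequality with weight $\gamma_i/\mu$ at $\beta_i$ and weight $b/\mu$ at $0$. It gives $\Lambda'(\lambda)\ge\mu\,h(v/\mu)$. The lemma follows because $\psi'(w)=\Lambda'(\lambda)/(1-w)$. ∎

## 4. Proof of Theorem 1

Now $\mu=np$ and $\delta\ge1$. Put $q=1-p$ and $v_0=npq$.

**Step 1: the binomial model.** Let
$$\Lambda_0(\lambda)=n\log(q+pe^\lambda)-\lambda\mu,\qquad\psi_0(w)=\Lambda_0(\lambda).$$
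Then $\psi_0$ is a well, with
$$\psi_0'(w)=\frac{v_0w}{(1-w)(1-qw)} .$$
For $\Lambda_0$, the integrand $g$ of Proposition 8 equals
$$\frac{v_0\,e^{\lambda t}}{(q+pe^\lambda)^{n+1}} .$$
The substitution $x=pe^\lambda/(q+pe^\lambda)$ turns $g\,d\lambda$ into a constant multiple of $x^{t-1}(1-x)^{n-t}\,dx$, and it sends $\lambda=0$ to $x=p$. Hence $L(\psi_0)$ and $R(\psi_0)$ are finite, and
$$\frac{L(\psi_0)}{R(\psi_0)}=\frac{T_{n,p}(t)}{1-T_{n,p}(t)}. \tag{12}$$

**Step 2: Hoeffding's comparisons.** Write $\mathbb EX_i=r_i\pi_i$, so that $\sum r_i\pi_i=np$. By concavity of $\pi(1-\pi)$,
$$v\le\sum_i r_i^2\pi_i(1-\pi_i)\le\sum_i r_i\pi_i(1-\pi_i)\le v_0. \tag{13}$$
By concavity of $x^{r_i}$ and by (6),
$$\log\mathbb Ee^{\lambda X_i}\le r_i\log\mathbb Ee^{\lambda X_i/r_i}\le r_i\log(1-\pi_i+\pi_ie^\lambda).$$
Summing over $i$ and using the concavity of the logarithm gives
$$\psi\le\psi_0. \tag{14}$$

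**Step 3: comparison at equal variance.** Put $c=\sqrt{v/v_0}\in(0,1]$, so that $v/\mu=c^2q$. We have the identity
$$(1-cw)(1-cqw)-(1-w)(1-c^2qw)=(1-c)(1-cq)\,w .$$
All four factors on the left are positive for $w<1$. Together with Lemma 9, this gives, for either sign of $w$,
$$\psi'(w)\ \ge\ \frac{c^2v_0w}{(1-w)(1-c^2qw)}\ \ge\ \frac{c^2v_0w}{(1-cw)(1-cqw)}\ =\ \frac{d}{dw}\,\psi_0(cw).$$
Integrating from $0$, we obtain
$$\psi(w)\ge\psi_0(cw)\quad(0<w<1),\qquad\psi(w)\le\psi_0(cw)\quad(w<0). \tag{15}$$
Both inequalities are strict if $c<1$.

**Step 4: comparison of level sets.** Fix $u>0$. Let $w_\pm$ be the roots of $\psi=u$, and let $z_\pm$ be the roots of $\psi_0=u$.

On the positive side, (15) and (14) give $\psi_0(cw_+)\le u\le\psi_0(w_+)$. On the negative side, (15) gives $\psi_0(cw_-)\ge u$. Therefore
$$cw_+\le z_+\le w_+,\qquad w_-\le cw_-\le z_-<0 .$$
Since $\delta\ge1$, the function $(1-w)^{1-\delta}$ is nondecreasing in $w$. It follows that
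$$K(w_+)\ge c\,K(z_+),\qquad K(w_-)\le c\,K(z_-).$$
By (11), $R(\psi)\ge cR(\psi_0)$ and $L(\psi)\le cL(\psi_0)$. Now (10) and (12) yield
$$\frac F{1-F}\le\frac{\theta\, c\,L(\psi_0)}{\theta\, c\,R(\psi_0)}=\frac{T_{n,p}(t)}{1-T_{n,p}(t)} .$$
This proves (2).

**Step 5: equality.** If $c<1$, the inequalities (15) are strict, and so $F<T_{n,p}(t)$.

Suppose that some admissible sum attains equality in (2). Then $F=T_{n,p}(t)$, so every two-point extremal sum has $v=v_0$. Equality throughout (13) forces $\pi_i=p$, $r_i=1$ and $X_i\sim\mathrm{Bernoulli}(p)$ for every $i$. By Lemma 6, the same is true of every extremal sum. Its tail probability is $T_{n,p}(\lceil t\rceil)$, so $t$ is an integer. The converse is immediate. ∎

## 5. Proof of Theorem 2

Let $G_a$ denote a gamma variable with shape $a$ and scale $1$. The model is now the well $v\varphi$, where
$$\varphi(w)=-w-\log(1-w),\qquad\varphi'(w)=\frac w{1-w}.$$
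It corresponds to the variable $v-\mathrm{Po}(v)$. For $0<\delta<1$ and $v>0$, the substitution $y=1-w$ gives
$$L(v\varphi)=v\int_1^\infty y^{v-\delta}e^{v(1-y)}\,dy,\qquad R(v\varphi)=v\int_0^1y^{v-\delta}e^{v(1-y)}\,dy. \tag{16}$$
In particular,
$$\frac{L(v\varphi)}{L(v\varphi)+R(v\varphi)}=\mathbb P(G_{v-\delta+1}>v). \tag{17}$$

The case $\delta=\log2$ of the next lemma is a known bound on the gamma median [BP]. We include a short proof.

**Lemma 10.** *If $s\ge0$ and $0<\delta\le\log2$, then $\mathbb P(G_{s+1}>s+\delta)\le e^{-\delta}$.*

*Proof.* The function
$$e^x\,\mathbb P(G_{s+1}>x)=\frac1{\Gamma(s+1)}\int_0^\infty(x+z)^se^{-z}\,dz$$
is nondecreasing in $x\ge0$. So it suffices to treat $\delta=\log2$. By (17), we must then show that $R(v\varphi)\ge L(v\varphi)$ for all $v\ge\delta$. Equality holds at $v=\delta$.

Put $\varepsilon=1-\log 2\in(0,1/3)$. For $u>0$, let $y_1<1<y_2$ be the roots of $y-1-\log y=u$. By (11),
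$$R(v\varphi)-L(v\varphi)=v\int_0^\infty D(u)e^{-vu}\,du,\qquad D(u)=\frac{y_1^\varepsilon}{1-y_1}-\frac{y_2^\varepsilon}{y_2-1}.$$

The quantity $r=y_2-y_1=\log(y_2/y_1)$ increases from $0$ to $\infty$ with $u$. In terms of it, $y_1=r/(e^r-1)$ and $y_2=e^ry_1$. Hence $D(u)$ has the sign of
$$E(r)=1+(r-1)e^r+(1+r)e^{\varepsilon r}-e^{(1+\varepsilon)r}.$$

By Rolle's theorem, a nonzero function $\sum_jP_j(r)e^{\alpha_jr}$, with polynomials $P_j$ and distinct real $\alpha_j$, has at most $\sum_j(\deg P_j+1)-1$ real zeros counted with multiplicity. So $E$ has at most five. Near $0$,
$$E(r)=\tfrac16(1-3\varepsilon)r^3+O(r^4),$$
which leaves at most two positive zeros. Also $E>0$ for small $r>0$ and $E<0$ for large $r$, so the number of positive zeros is odd. Thus there is exactly one.

Therefore $D$ changes sign exactly once, from positive to negative, at some $u_0$. For $v\ge\delta$,
$$\int_0^\infty D(u)e^{-vu}\,du\ \ge\ e^{-(v-\delta)u_0}\int_0^\infty D(u)e^{-\delta u}\,du=0 .\qquad∎$$

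*Proof of Theorem 2.* By monotonicity in $\delta$, we may assume $\delta\le\log2$. After translation, the $n$ summands lie in $[0,1]$. If $\mu=0$ or $\mu+\delta>n$, the probability is zero. Otherwise take a two-point extremal sum for $t=\mu+\delta$. We must show that $F<e^{-\delta}$.

For $0<\rho<1$ and $0\ne w<1$ we have $w/(1-\rho w)>w$. So Lemma 9 gives $\psi'(w)>v\varphi'(w)$ for $w\ne0$. Hence $\psi>v\varphi$ on $(0,1)$ and $\psi<v\varphi$ on $(-\infty,0)$. Each root of $\psi=u$ therefore lies strictly to the left of the corresponding root of $v\varphi=u$.

Since $0<\delta<1$, the function $K$ is strictly increasing on $(-\infty,0)$ and strictly decreasing on $(0,1)$. By (10) and (11),
$$F<\theta L(v\varphi),\qquad1-F>\theta R(v\varphi). \tag{18}$$

*Case $v\ge\delta$.* By (18), (17) and Lemma 10 with $s=v-\delta$,
$$F<\mathbb P(G_{v-\delta+1}>v)\le e^{-\delta}.$$

*Case $v<\delta$.* Since $ye^{1-y}\le1$, it follows from (18), (16) and (8) that
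$$1-F>\theta v\int_0^1y^{-\delta}\bigl(ye^{1-y}\bigr)^v\,dy\ \ge\ \theta v\int_0^1e^{\delta(1-y)}\,dy=\frac{\theta v}\delta(e^\delta-1)\ \ge\ F(e^\delta-1).$$
So again $F<e^{-\delta}$.

*Sharpness.* For $S\sim\mathrm{Bi}(n,1-\delta/n)$, the probability in question is $(1-\delta/n)^n$, which tends to $e^{-\delta}$. For $S\sim\mathrm{Bi}(n,1/2)$, it tends to $1/2$.

*Medians.* The inequality for $S$ and $-S$ at $\delta=\log2$ gives $|M-\mathbb ES|<\log 2$. For $\delta<\log 2$ and large $n$, the variable $\mathrm{Bi}(n,1-\delta/n)$ has median $n$ and mean $n-\delta$. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 3.** The cases $m=0$ and $m=n$ are trivial. Otherwise, Theorem 1 with $t=m+1$ gives $\mathbb P(S<m+1)\ge q_m$, with equality for the binomial law. The second statement follows from the theorem of [BPR, S] quoted in the introduction. ∎

For the other two corollaries we need the estimate
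$$T_{n,(s-1)/n}(s)\ge\tfrac14\qquad(2\le s\le n). \tag{19}$$
To see it, apply Theorem 1 to two fair coins and $n-2$ constants with sum $s-2$.

**Proof of Corollary 4.** The first statement is Theorem 1. For the second, we may assume $1\le k\le n$ and $0<p<1$. Put
$$B(x)=\mathbb P(\mathrm{Bi}(n,x/n)\ge k).$$
This function is increasing. It is also log-concave, being the distribution function of a log-concave (scaled beta) density. Theorem 2, applied to $-\mathrm{Bi}(n,k/n)$, gives $B(k)\ge1/2$. We show that $\mathbb P(S\ge k)\le2B(\mu)$ in each of four cases.

- If $\mu\ge k$, then $2B(\mu)\ge1$.
- If $\mu\le k-1$, Theorem 1 applies.
- If $k=1$ and $\mu<1$, then $\mathbb P(S\ge1)\le\mu\le2(1-e^{-\mu})\le2B(\mu)$.
- If $k\ge2$ and $\mu=k-\delta$ with $0<\delta<1$, then log-concavity and (19) give
$$2B(\mu)\ge2B(k)^{1-\delta}B(k-1)^\delta\ge2^{-\delta}\ge\max\{e^{-\delta},\tfrac12\},$$
and Theorem 2 applies.

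The constant $2$ cannot be lowered: take $X_i\equiv1/2$ and $k=n/2$, and let $n\to\infty$ through even values. ∎

**Proof of Corollary 5.** The cases $p=0$ and $p=1$ are trivial. Let $\tau(s)=\mathbb P(S\ge s)$. We claim that $p<\ell(s)$ implies $\tau(s)\le\alpha$.

For $s<2$ this is Markov's inequality. For $s\ge2$, (19) and $\alpha\le1/4$ give $\ell(s)\le(s-1)/n$. So Theorem 1 applies, and
$$\tau(s)\le T_{n,p}(s)<T_{n,\ell(s)}(s)=\alpha .$$
This proves the claim. Hence $\mathbb P(p<\ell(S))\le\mathbb P(\tau(S)\le\alpha)\le\alpha$.

For optimality, suppose that $\tilde\ell$ is nondecreasing and $\tilde\ell(k)>\ell(k)$. Choose $p<1$ with $\ell(k)<p<\tilde\ell(k)$. If $k\ge2$, take $S\sim\mathrm{Bi}(n,p)$. If $k=1$, require also $np<1$ and let $S$ be a single Bernoulli$(np)$ variable. In both cases
$$\mathbb P\bigl(p<\tilde\ell(S)\bigr)\ge\mathbb P(S\ge k)>\alpha .\qquad∎$$

## 7. Two remarks

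**Non-integer thresholds.** Theorem 1 also improves (1) between integers. Let $n$ be an integer and $t=k+s$, with $k\in\{1,\dots,n-1\}$ and $0<s<1$. Write
$$T_{n,p}(t)=\frac{n!}{\Gamma(t)\Gamma(n+1-t)}\int_0^px^{t-1}(1-x)^{n-t}\,dx .$$
The integral is log-convex in $t$. By Bernoulli's inequality, $\Gamma(j+s)/(\Gamma(j)j^s)$ increases with the integer $j\ge1$, so it is at least $\Gamma(1+s)>0.885$. Applying this to both gamma factors gives
$$T_{n,p}(t)\le1.28\;T_{n,p}(k)^{1-s}\,T_{n,p}(k+1)^s .$$
So for all real $t\ge np+1$, Bentkus's log-linear bound holds with $1.28$ in place of $e$.

**Independence is essential.** Theorem 1 fails for martingales, so no argument that also covers martingales can prove it. Take $n=4$, and let the $X_i$ be fair coins until $\sum(X_i-\frac12)$ first reaches $1$. Let them equal $\frac12$ afterwards. Every conditional mean is $\frac12$, but
$$\mathbb P(S\ge3)=\tfrac6{16}>\tfrac5{16}=\mathbb P\bigl(\mathrm{Bi}(4,\tfrac12)\ge3\bigr).$$
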